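\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hN}{\widehat{\mathcal N}}
\newcommand{\hX}{\widehat X}
\newcommand{\hY}{\widehat Y}
\newcommand{\ka}{\kappa}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\nexp}[1]{\|#1\|_{\rm exp}}
\newcommand{\npol}[1]{\|#1\|_{\rm pol}}

\begin{document}

\begin{center}
{\large\sc Local Observables and the Black Hole Exchange Algebra.}\\[4mm]
Claude. Autonomous unpublished manuscript\\[9mm]
{\sc Abstract}
\end{center}

\noindent
Gravitational shock waves prevent the matter that falls into a black hole from
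commuting with the Hawking radiation. It has been an open question whether the
quantum theory defined by this exchange algebra has any observables localized
in a bounded region. In this note we prove that it does. For $N$ massless
scalar fields and gravitational coupling $\ka$, every causal diamond of area
larger than a numerical constant times $N\ka$ carries observables that commute
exactly with everything at spacelike separation, and that create a dense set of
states from the vacuum. The diamonds along any Cauchy surface generate all
operators of the theory. The proof is non-perturbative. For $N=\infty$ we prove
the opposite: there are no local observables, and complementarity holds in a
sharp form.

\section{Introduction.}

A particle that falls into a black hole moves the horizon outward by a tiny
amount, and so delays every out-going ray that it crosses. The red-shift
magnifies this delay exponentially, and for the quanta of the Hawking radiation
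\cite{hawking} it soon becomes large. Following 't~Hooft \cite{thooft},
Schoutens, Verlinde and Verlinde \cite{svv} treated the in-falling momentum as
an operator, and found that the in-falling and out-going fields then obey an
exchange algebra instead of commuting (see also \cite{kvv}). They concluded
that the usual commutativity of observables on a Cauchy surface breaks down,
and that measurements of the two kinds of fields are complementary.

The fields that enter the exchange algebra, however, are asymptotic ones. To
decide whether locality is really lost, one has to ask whether the same theory
contains {\it other} operators, attached to bounded regions, that commute at
spacelike separation and are numerous enough to describe all of its states.

The exchange algebra has since been met from several directions. It governs
scrambling \cite{ss}, and its $S$-matrix is that of the long string
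\cite{dfg} and of the $T\bar T$ deformation. Dybalski and Tanimoto
\cite{dt,tanimoto} constructed the corresponding quantum theory rigorously, as
an instance of the deformation introduced in \cite{bls}. Penington and Tabor
\cite{pt} obtained it, under the name of modular-twisted product, as the
algebra of a black hole exterior. These works show that there are good algebras
of observables for {\it infinite wedges}, and that the algebras of opposite
wedges are each other's commutants.

For bounded regions the question was left open in \cite{dt,tanimoto}, and we
know of no later solution. The standard existence proof \cite{lechner} needs a
mass gap and a regularity condition on the $S$-matrix, and both fail here.
Several results in fact point to a negative answer. The analogous deformation
in higher dimensions is not local in this sense \cite{bls}. Lechner and
Scotford \cite{ls} showed that its massive two-dimensional version has no
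observables on light-like intervals. Dubovsky, Flauger and Gorbenko \cite{dfg}
argued that the present model has no local off-shell observables, and the
candidates for point-like fields have non-local correlation functions
\cite{cardy}.

In this note we prove that the answer is nevertheless positive, for any finite
number $N$ of matter fields and for all regions larger than a fixed multiple of
$\sqrt N$ Planck lengths. This length comes from a competition between two
exponentials. To control the matter fields over a distance $L$ costs a factor
$e^{{\rm const}\cdot NL}$. A shock wave can move a field over that distance
only if it carries momentum of order $L/\ka$, and in the states we need this
is suppressed by $e^{-{\rm const}\cdot L/\ka}$. We also show that the
restriction to finite $N$ cannot be dropped.

In section 2 we define the model, state the results and treat $N=\infty$. In
section 3 we prepare some estimates for free fields. We add the gravitational
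interaction in section 4, where we complete the proof and discuss its
consequences.

\section{The Exchange Algebra in the $s$-Wave Sector.}

\subsection{The shock wave $S$-matrix.}

Let $u$ label the in-going and $v$ the out-going light rays outside a black
hole of mass $M$, formed at $u=u_0$. The result of \cite{svv} is
\begin{equation}\label{ex}
\phi_{out}(v)\,\phi_{in}(u)=
\exp\big(i\ka\, e^{(v-u)/4M}\partial_v\partial_u\big)\,
\phi_{in}(u)\,\phi_{out}(v),
\end{equation}
with $\ka>0$ of the order of Newton's constant. In the Kruskal coordinates
$x=4Me^{(u-u_0)/4M}$ and $y=-4Me^{-(v-u_0)/4M}$ the exponent is
$i\ka\,\partial_x\partial_y$. As in \cite{tanimoto,pt} we let $x$ and $y$ run
over the whole real line. Both increase towards the future, and the exterior is
the wedge $x>0$, $y<0$.

The Hilbert space is $\cH=\cH_{in}\otimes\cH_{out}$, with vacuum $\Omega$. Each
factor is the Fock space of $N$ chiral currents $j_a\propto\partial\phi_a$,
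with $\br{j_a(x)j_b(x')}=-\delta_{ab}/4\pi^2(x-x'-i0)^2$. We write $\cA(I)$ and
$\cB(J)$ for the von Neumann algebras generated on the two factors by the
operators $e^{ij_a(f)}$, with $f$ supported in $I$ or $J$. Translations of $x$
and $y$ have positive generators $P$ and $Q$, with
$e^{itP}j(x)e^{-itP}=j(x+t)$. We put
\begin{equation}
S=e^{i\ka PQ},\qquad \widetilde Z=S^*ZS .
\end{equation}
A plain field describes a wave before the collision, and a tilde describes it
afterwards. The tilde replaces the argument $x$ by $x-\ka Q$, and $y$ by
$y-\ka P$. Since $[P,j(x)]=-i\partial_xj(x)$, the relation (\ref{ex}) holds for
the in-falling fields in $\cA$ and the out-going fields in $\widetilde\cB$. The
Hawking radiation is $\widetilde\cB(<0)$. We take this as the exact definition
of the model.

\subsection{Wedges and diamonds.}

The wedges to the right and to the left of a point $(x,y)$ have the algebras
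\begin{equation}\label{wedge}
\cR(x,y)=\cA(>x)\vee\widetilde\cB(<y),\qquad
\cL(x,y)=\widetilde\cA(<x)\vee\cB(>y),
\end{equation}
where $\vee$ denotes the generated von Neumann algebra. Each is generated by
the waves that enter and leave its wedge at infinity. The two commute, because
$P$ and $Q$ are positive and the tilde therefore moves arguments only to the
past. It is shown in \cite{tanimoto,pt} that $\Omega$ is cyclic for both, and
that $\cR(x,y)'=\cL(x,y)$, where the prime denotes the commutant.

Now let $O=(x_1,x_2)\times(y_1,y_2)$ be a causal diamond, of area
$|O|=(x_2-x_1)(y_2-y_1)$. Its causal complement consists of two wedges, and an
observable is localized in $O$ if it commutes with both:
\begin{equation}\label{local}
\cN(O)=\cR(x_2,y_1)\vee\cL(x_1,y_2),\qquad \cM(O)=\cN(O)' .
\end{equation}
Equivalently $\cM(O)=\cL(x_2,y_1)\cap\cR(x_1,y_2)$. These algebras grow with
$O$, are covariant under translations and boosts, and commute when their
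diamonds are spacelike separated. The open question is whether they contain
anything but multiples of the identity.

We will prove that there is a numerical constant $C_*$ for which the following
statements hold, for every $\ka>0$. In the first two $N$ is finite and $O$ is
{\it large}, by which we mean that
\begin{equation}\label{large}
|O|>C_*N\ka .
\end{equation}

\medskip\noindent
(1) {\it Let $z(\tau)=(x(\tau),y(\tau))$ be a continuous curve with
$x\to\pm\infty$ and $y\to\mp\infty$ as $\tau\to\pm\infty$, for instance a Cauchy
surface. Then the algebras $\cM(O+z(\tau))$ generate all bounded operators on
$\cH$.}

\medskip\noindent
(2) {\it The vectors $\cM(O)\Omega$ are dense in $\cH$.}

\medskip\noindent
(3) {\it If $N=\infty$, then $\cM(O)={\mathbb C}1$ for every diamond. Moreover,
an exterior observable $Z\in\cR(0,0)$ that commutes with the radiation
$\widetilde\cB(J)$ in some interval $J\subset(-\infty,0)$, however short,
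belongs to $\widetilde\cB(<0)$.}

\subsection{Infinitely many flavors.}

We begin with (3), which is a law of large numbers. Let the interval $J$ lie to
the past of the interval $J'$, and let $f,f'\geq0$ be non-zero test functions
supported in them. In $\cB(J')\vee\widetilde\cB(J)$ consider the averages
\begin{equation}
\frac1m\sum_{a=1}^m e^{ij_a(f')}\,S^*e^{ij_a(f)}S .
\end{equation}
For a fixed value $p$ of $P$ the terms act on different flavors. On vectors in
which finitely many flavors are excited, the average therefore converges as
$m\to\infty$ to the vacuum expectation value of one term,
\begin{equation}\label{lln}
{\rm const}\cdot\exp\int\! dy\,dy'\,
\frac{f(y)f'(y')}{4\pi^2(y'-y+\ka p)^2}\, .
\end{equation}
The averages have norm at most one, so they converge strongly to this function
of $P$. The function is strictly decreasing. Hence
$\cB(J')\vee\widetilde\cB(J)$ contains all bounded functions of $P$.

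It follows that any $Z\in\cM(O)$ commutes with $P$, and likewise with $Q$. Thus
$Z\Omega$ is proportional to $\Omega$. Since $\Omega$ is cyclic for $\cN(O)$,
the operator $Z$ is a number.

Next let $Z\in\cR(0,0)$ commute with $\widetilde\cB(J)$. It commutes with
$\cB(>0)$, hence with $P$, and hence with all translates of
$\widetilde\cA(<0)$. Therefore $Z=\widetilde b$ for an operator $b$ on
$\cH_{out}$. On the subspace $P=0$ we have $Z=b$, so $b$ commutes with
$\cB(>0)$. By the duality $\cB(>0)'=\cB(<0)$ of free currents, this proves (3).

\section{A Doubled Description of the Matter Fields.}

From now on $N$ is finite. The difficulty with $\cN(O)$ is that both wedges are
dressed with the same operators $P$ and $Q$. We will therefore put them on two
different copies of the matter fields, each with its own momenta, and show that
the true vacuum is a density matrix in this doubled system. The present section
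contains the part of the argument that does not involve $\ka$.

\subsection{Some general tools.}

It is convenient to use bounded fields. Take $n=2N$ real chiral fermions, with
\begin{equation}
\br{\psi(x)\psi(x')}=G(x-x'),\qquad G(x)=\frac1{2\pi i(x-i0)},\qquad
\|\psi(f)\|\leq\|f\|_{L^2}.
\end{equation}
We suppress flavor indices, and call the out-going fermions $\chi(y)$. The
$\psi$'s and $\chi$'s act on different tensor factors and commute. By
bosonization \cite{cr} the $N$ currents are fermion bilinears. The operator
$e^{ij(f)}$ lies in the von Neumann algebra generated by the even polynomials in
the fermions on any interval containing the support of $f$. On the subspace
generated from the vacuum by the currents we recover $\cH$, $P$ and $Q$.

We will also use the Borchers--Arveson theorem \cite[Theorem 3.2.46]{br}. Let
$\cG$ be a von Neumann algebra on a Hilbert space $\cK$, invariant under
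conjugation by $e^{itH}$ with $H\geq0$. Then the same automorphisms are
implemented by unitaries $e^{itP_\cG}\in\cG$ with $P_\cG\geq0$. There is a
canonical choice, for which the spectral subspace $P_\cG\geq p$ is
\begin{equation}\label{ba}
\bigcap_{s<p}\overline{{\rm span}}\;\cG_s\cK ,
\end{equation}
where $\cG_s$ consists of the elements of $\cG$ with energy transfer in
$[s,\infty)$.

A linear functional is called {\it normal} if it has the form
$Z\mapsto{\rm tr}\,\rho Z$ with $\rho$ of trace class, and we use the same
letter for both. Norm limits of normal functionals on a von Neumann algebra are
normal. Below, $C$ denotes numerical constants, $C_n$ denotes constants that
depend only on $n$, and for a number $x$ we write $\br{x}=1+|x|$.

\subsection{Two lines with separate momenta.}

Take two anticommuting copies $\psi^0_1,\psi^0_2$ of the in-falling fermions,
on a Fock space $\cK_{in}$ with vacuum $\Xi$ and momentum $P^0$. We define new
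fields by a position dependent rotation,
\begin{equation}\label{rot}
\psi_1+i\psi_2=e^{i\theta}(\psi^0_1+i\psi^0_2),\qquad
\theta(x)=\frac\pi2\,h(-x),\qquad
h(x)=\frac1{\sqrt\pi}\int_{-\infty}^x\! e^{-t^2}dt ,
\end{equation}
and say that they live on line 1 and line 2. The right end of line 1 and the
left end of line 2 are then the two ends of the single field $\psi_1^0$. This
builds in the long-range correlations between opposite wedges. The
representation (\ref{rot}) is a charged sector of the type studied in
\cite{bmt}; for related uses of a local exchange or rotation of two copies see
\cite{flip}.

We first need a Hamiltonian. For a real Schwartz function $f$, rotation by the
angle $f$ is implemented by a unitary $W(f)$, the exponential of a current
\cite{cr}. These unitaries are translation covariant, satisfy
$W(f_1)W(f_2)=W(f_1+f_2)$ up to a phase angle proportional to
$\int f_1\partial f_2$, and have
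\begin{equation}\label{weyl}
\br{\Xi|W(f)|\Xi}=\exp\Big(-\frac n{8\pi^2}\int_0^\infty\! dk\,k\,
|\check f(k)|^2\Big),\qquad \check f(k)=\int\! dx\,e^{ikx}f(x).
\end{equation}
It follows that $W(f)$ is strongly continuous in $f$ for the Sobolev norm
$H^1$: on $\Xi$ this is a consequence of these relations, and the rotated
smeared fields are norm continuous in $f$.

Put $\theta_\epsilon=e^{-\epsilon^2x^2}\theta$ and
$f_{\epsilon,t}(x)=\theta_\epsilon(x)-\theta_\epsilon(x-t)$. Then
\begin{equation}\label{ueps}
W(\theta_\epsilon)\,e^{itP^0}\,W(\theta_\epsilon)^*
=e^{i\gamma}\,W(f_{\epsilon,t})\,e^{itP^0},\qquad
\gamma\propto\int f_{\epsilon,t}\,\partial\theta_\epsilon .
\end{equation}
As $\epsilon\to0$ we have $\partial\theta_\epsilon\to\partial\theta$ in $L^2$,
so $f_{\epsilon,t}$ tends in $H^1$ to the Schwartz function $f_{0,t}$. Thus
(\ref{ueps}) converges strongly to a continuous unitary group $e^{itH}$, which
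translates $\psi_1$ and $\psi_2$. Positivity of the generator survives strong
limits, so $H\geq0$. From (\ref{weyl}) and the Weyl relations we find
\begin{equation}
\br{\Xi|e^{itH}|\Xi}=\exp\Big(\frac n{16}\int_0^\infty\frac{dk}k\,
e^{-k^2/2}\,(e^{itk}-1)\Big).
\end{equation}
This is an entire function of $t$. Hence $H$ has finite exponential moments of
all orders in the state $\Xi$.

Let $P_i$ be the canonical generator (\ref{ba}) for the algebra of line $i$.
Being canonical, it commutes with $H$ and with the fermion parity $\Gamma$. Its
spectral projections are therefore limits of {\it even} polynomials in
$\psi_i$. So $P_1$ and $P_2$ commute, and each translates its own line and
leaves the other fixed. The subspace (\ref{ba}) is contained in the subspace
$H\geq p$, which gives $P_i\leq H$. We conclude that
\begin{equation}\label{moment}
\|e^{\sigma E}\,\Xi\|<\infty,\qquad E=P_1+P_2 ,
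\end{equation}
for every $\sigma$. We fix $\sigma=1/8$.

Finally, the dilation $x\to\lambda x$ of both lines is implemented by
$W(\theta-\theta(\cdot/\lambda))$ times the dilation of Fock space. This
unitary is strongly continuous in $\lambda$, and by (\ref{ba}) it maps $P_i$ to
$\lambda P_i$.

\subsection{Changing the two-point function.}

For functionals on the operators on $\cK_{in}$ we use two weighted trace norms,
\begin{equation}
\nexp\rho=\|e^{\sigma E}\rho\,e^{\sigma E}\|_1,\qquad
\npol\rho=\|(1+E)^3\rho\,(1+E)^3\|_1\leq C\nexp\rho .
\end{equation}
For a kernel $K(x,x')$, carrying line and flavor indices, the same symbols
denote the trace norm after its Fourier transform has been multiplied in each
variable by $e^{\sigma|k|}$ or $(1+|k|)^3$.

For a test function $f$ on the two lines define the graded commutator
\begin{equation}
\delta_f(Z)=\psi(f)Z-\Gamma Z\Gamma\,\psi(f).
\end{equation}
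It contracts $f$ with one field of a polynomial, and any two such maps
anticommute. Since $E$ translates both lines,
$e^{\pm\sigma E}\psi(f)e^{\mp\sigma E}$ is bounded by the $L^2$ norm of $f$
with weight $e^{\sigma|k|}$. By repeated commutation with $E$ there is a
similar bound for the polynomial weight. For $K=\sum_rf_r\otimes f'_r$ put
$\delta_K=\frac12\sum_r\delta_{f'_r}\delta_{f_r}$. The singular value
decomposition of the weighted kernel then gives
\begin{equation}\label{dk}
\|\rho\circ\delta_K\|\leq C\,\|K\|\,\|\rho\|
\end{equation}
in either norm.

The maps $\delta_K$ commute with one another, and depend only on the
antisymmetric part of $K$. For antisymmetric $K$, the map $\delta_K$ contracts
one pair of fields with $K$, with the sign prescribed by Wick's rule. Its
exponential sums over all ways of contracting any number of pairs. Hence, if
$\rho_\Xi$ denotes the state $\Xi$, then $\rho_\Xi\circ\exp\delta_K$ obeys
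Wick's rule with the two-point function shifted by $K$. It need not be
positive.

We estimate trace norms as follows. Suppose that $K$ and its first derivatives
are bounded by
\begin{equation}\label{crit}
A\,\br{x-x_0}^{-1}\br{x'-x_0}^{-1}
\end{equation}
for some real $x_0$. Then $\|K\|_1\leq CA$ for each flavor. To see this, take
$x_0=0$ and tile the plane by unit squares $I_r\times I_s$. Collect the squares
with $|s|\geq|r|$ into rows and the others into columns. Row $r$ defines a map
from $L^2$ to $H^1(I_r)$ with Hilbert--Schmidt norm at most $CA\br r^{-3/2}$.
The inclusion of $H^1(I_r)$ in $L^2(I_r)$ is also Hilbert--Schmidt, so the row
has trace norm at most $CA\br r^{-3/2}$. This is summable, and the same holds
for the columns.

If $K$ is holomorphic in the strip $|{\rm Im}\,x|,|{\rm Im}\,x'|\leq1/4$ and is
bounded there by (\ref{crit}), we can apply this, with Cauchy's estimate, to the
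four kernels $K(x\pm i\sigma,x'\pm i\sigma)$. Since
$e^{\sigma|k|}\leq e^{\sigma k}+e^{-\sigma k}$, a kernel diagonal in flavor then
has $\nexp K\leq CnA$.

\subsection{Approaching the vacuum correlations.}

We want to reproduce the expectation values $\br{\Omega|Z_1e^{-P}Z_2|\Omega}$ of
a single line, with $Z_1$ placed on line 1 and $Z_2$ on line 2. These obey
Wick's rule, with two-point function $G(x-x')$ on each line and $G(x-x'-i)$
between them. Subtracting the two-point function of $\Xi$ leaves the
antisymmetric kernel
\begin{equation}\label{delta}
\begin{split}
2\pi i\,\Delta_{11}=2\pi i\,\Delta_{22}
&=\frac{1-\cos(\theta(x)-\theta(x'))}{x-x'}\,,\\
2\pi i\,\Delta_{12}
&=\frac1{x-x'-i}-\frac{\sin(\theta(x')-\theta(x))}{x-x'}\,.
\end{split}
\end{equation}
It is holomorphic in the strip and bounded there by $C/\br{x-x'}$. To make it
trace class we cut it off. For $L\geq0$ let $h_L$ be $h(x+L)$ on line 1 and
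$h(L-x)$ on line 2, and put
\begin{equation}
\Delta^L(x,x')=h_L(x)\Delta(x,x')h_L(x'),\qquad
\rho_L=\rho_\Xi\circ\exp\delta_{\Delta^L}.
\end{equation}

We first check (\ref{crit}) for $\Delta^0$, with $x_0=0$. In the strip, $h$
approaches its limits $0$ and $1$ at a Gaussian rate. A Gaussian in either
variable times $1/\br{x-x'}$ satisfies (\ref{crit}). The block $\Delta_{11}$ is
bounded by $C(|\theta(x)|+|\theta(x')|)/\br{x-x'}$, and $h\theta$ has Gaussian
decay at both ends, so this block is of the required form. The same holds for
$\Delta_{22}$, with $\theta-\pi/2$ in place of $\theta$. In $\Delta_{12}$ the
cut-off supplies a Gaussian unless ${\rm Re}\,x\geq1$ and
${\rm Re}\,x'\leq-1$. In that region the sine equals one up to Gaussian terms,
and what remains is bounded by $C|x-x'|^{-2}\leq C\br x^{-1}\br{x'}^{-1}$.

Next, $\partial_L\Delta^L=g_L\Delta h_L+h_L\Delta g_L$. Here
$g_L=\partial_Lh_L$ is a Gaussian centered at $-L$ on line 1 and at $+L$ on line
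2. Each block of each term satisfies (\ref{crit}) with $x_0=\mp L$, uniformly
in $L$, and so do the terms of the second derivative. Thus $\Delta^L$ is
continuously differentiable in the exponential norm, and
$\nexp{\Delta^L}\leq Cn(1+L)$. By (\ref{moment}) and (\ref{dk}) there is a
numerical constant $c\geq1$ such that
\begin{equation}\label{growth}
\nexp{\rho_L}\leq C_n\,e^{cnL},\qquad
\partial_L\rho_L=2\rho_L\circ\delta_{g_L\Delta h_L}.
\end{equation}

Although $\rho_L$ grows, it changes mainly far from the origin. With a smooth
step of unit width, split $g_L$ into a far and a near part. On line 1 these are
supported in $x\leq-L/2$ and in $x\geq-L/2-1$, and on line 2 in the mirror
images. The near part and its first four derivatives are bounded by
$Ce^{-L^2/8}\br{x\pm L}^{-2}$. We apply (\ref{crit}) to the kernels
differentiated up to three times in each variable, and obtain
\begin{equation}\label{split}
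\partial_L\rho_L=\tau^{far}+\tau^{near},\qquad
\npol{\tau^{far}}\leq C_ne^{cnL},\qquad
\npol{\tau^{near}}\leq C_ne^{cnL-L^2/8}.
\end{equation}
The functional $\tau^{far}$ contracts one field with the far part of $g_L$. It
therefore {\it vanishes} on any polynomial whose fields are supported in
\begin{equation}\label{supp}
x\geq-L/2\ \ \mbox{on line 1},\qquad x\leq L/2\ \ \mbox{on line 2}.
\end{equation}

For the out-going fields we repeat the construction with $\theta$ and $h_L$
evaluated at $-y$. This gives fields $\chi_1,\chi_2$ on a space $\cK_{out}$,
momenta $Q_1,Q_2$, and functionals $\rho'_L$. The estimates are unchanged,
except that (\ref{supp}) becomes $y\leq L/2$ on line 1 and $y\geq-L/2$ on line
2.

\section{Including the Back Reaction.}

\subsection{Removing the gravitational dressing.}

Consider the two wedges with apex at the origin. By a {\it right word} $X$ we
mean a finite product of factors $\psi(f)\psi(f')$ supported in $x>0$ and
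$S^*\chi(f)\chi(f')S$ supported in $y<0$. A {\it left word} $Y$ is a product of
factors $S^*\psi(f)\psi(f')S$ supported in $x<0$ and $\chi(f)\chi(f')$
supported in $y>0$. The test functions are smooth and of compact support.

On $\cK=\cK_{in}\otimes\cK_{out}$ let $\hX$ be the same word in $\psi_1$,
$\chi_1$ and $S_1=e^{i\ka P_1Q_1}$. Let $\hY$ be the same word in $\psi_2$,
$\chi_2$ and $S_2=e^{i\ka P_2Q_2}$. Right and left words commute, with or
without hats, so the products $\hX\hY$ span a $*$-algebra. We call its weak
closure $\hN_0$.

The functionals of section 3 are adapted to ordinary polynomials, by which we
now mean strings of fields integrated against a Schwartz function of all the
arguments. An expansion in Hermite functions shows that these are bounded
operators, and depend continuously on the Schwartz function. To pass from words
to polynomials we undo the deformation of \cite{bls}.

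Write $\psi(f)=\int dl\,\check f(l)\psi[l]$ and
$\chi(f)=\int dk\,\check f(k)\chi[k]$, so that $\psi[l]$ raises $P$ by $l$ and
$\chi[k]$ raises $Q$ by $k$. Then
\begin{equation}
S^*\chi[k]S=e^{-i\ka kP}\chi[k],\qquad S^*\psi[l]S=e^{-i\ka lQ}\psi[l].
\end{equation}
In $X$ we move all these exponentials to the far left, and in $Y$ to the far
right. This multiplies the Fourier transformed test function by
\begin{equation}\label{phase}
\exp\Big(\pm i\ka\sum_{i<j}l_ik_j\Big),
\end{equation}
with the upper sign for $X$ and the lower sign for $Y$. The sum runs over all
pairs in which a $\psi[l_i]$ stands to the left of a $\chi[k_j]$. Dropping the
exponentials leaves polynomials $X^\flat$ and $Y^\flat$. Between a bra of
momenta $(p,q)$ and a ket of momenta $(p',q')$ we have
\begin{equation}\label{flat}
X^\flat=e^{i\ka(q-q')p}\,X,\qquad Y^\flat=e^{i\ka(p-p')q'}\,Y .
\end{equation}
To justify these manipulations, take vectors of bounded momentum and test
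functions with compactly supported Fourier transforms. All exponentials are
then convergent power series. The general case follows by continuity. The same
formulas hold with hats, and (\ref{flat}) shows in particular that
\begin{equation}\label{onvac}
\langle\Omega|X^\flat=\langle\Omega|X,\qquad
Y^\flat|\Omega\rangle=Y|\Omega\rangle .
\end{equation}

According to (\ref{flat}), the matrix elements of $\hX^\flat\hY^\flat$ are those
of $S_1\hX\hY S_2^*$ multiplied by
\begin{equation}\label{mult}
\exp(-i\ka p_1q'_1+i\ka p_2q'_2).
\end{equation}
Divide the values of $(p_1,p_2)$ and of $(q_1',q_2')$ into unit squares, with
corners $r$ and $s$ in ${\mathbb N}^2$. On each block write
$p_iq'_i=(p_i-r_i)(q'_i-s_i)+p_is_i+r_iq'_i-r_is_i$. The last three terms act by
unitaries on the left or the right. The exponential of the first is a power
series in left and right multiplications by contractions. Hence on each block
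(\ref{mult}) acts as a weak-$*$ continuous map of norm at most $e^{2\ka}$.

The corresponding block of a functional $\rho\otimes\rho'$ has trace norm at
most $\br r^{-3}\br s^{-3}\npol\rho\npol{\rho'}$, and this is summable over $r$
and $s$. For $\ka\leq1$ we thus obtain a normal functional
$[\rho,\rho']$ on $\hN_0$, bilinear in $\rho$ and $\rho'$, with
\begin{equation}\label{sharp}
[\rho,\rho'](\hX\hY)=(\rho\otimes\rho')(\hX^\flat\hY^\flat),\qquad
\big\|[\rho,\rho']\big\|\leq C\npol\rho\npol{\rho'} .
\end{equation}
This bound does not depend on the length of the words.

\subsection{Momentum versus distance.}

Put $\varphi_L=[\rho_L,\rho'_L]$. As $L\to\infty$ the kernel $\Delta^L$ tends to
$\Delta$ pointwise and boundedly. By Wick's rule, dominated convergence and
(\ref{onvac}),
\begin{equation}\label{point}
\lim_{L\to\infty}\varphi_L(\hX\hY)
=\br{\Omega|X^\flat e^{-P-Q}\,Y^\flat|\Omega}
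=\br{\Omega|X\,e^{-P-Q}\,Y|\Omega}.
\end{equation}
The main step is to show that $\varphi_L$ converges in {\it norm}, in spite of
the exponential growth in (\ref{growth}).

Consider the term $[\partial_L\rho_L,\rho'_L]$ in $\partial_L\varphi_L$, for
$L>0$. Let $\Pi$ project on $Q_1+Q_2\leq L/4\ka$, and write
$\rho'_L=\rho^{low}+\rho^{high}$ with $\rho^{low}=\Pi\rho'_L\Pi$. Since
$(1+E)^3e^{-\sigma E}\leq Ce^{-\sigma E/2}$, we have
\begin{equation}\label{high}
\npol{\rho^{low}}\leq C_ne^{cnL},\qquad
\npol{\rho^{high}}\leq C_ne^{cnL-\sigma L/8\ka}.
\end{equation}
We claim that
\begin{equation}\label{vanish}
[\tau^{far},\rho^{low}]=0 .
\end{equation}

Indeed, in $\hX^\flat$ the phase (\ref{phase}) replaces the test function
$f_i(x)$ of the $i$-th field $\psi$ by $f_i(x-\ka K_i)$. Here
$K_i=\sum_{j>i}k_j$ is the momentum supplied by the $\chi_1$'s to its right.
These act on a ket with $Q_1\leq L/4\ka$, since the fields of line 2 commute
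with $Q_1$. Because $Q_1$ is positive, only $K_i\geq-L/4\ka$ contributes. We may
therefore multiply the test function, for each $i$, by a smooth function of
$K_i$ that equals one above $-L/3\ka$ and zero below $-L/2\ka$. As $f_i$ is
supported in $x>0$, all fields $\psi_1$ are then supported in $x\geq-L/2$. In
$\hY^\flat$ both the supports and the sign in (\ref{phase}) are reversed, and
the same argument with $Q_2$ puts all fields $\psi_2$ in $x\leq L/2$. This is
the condition (\ref{supp}). So the functional in (\ref{vanish}) vanishes on
every $\hX\hY$, and being normal it vanishes on $\hN_0$.

The term $[\rho_L,\partial_L\rho'_L]$ is treated in the same way, with a cut on
$P_1+P_2$. The phase now translates the $j$-th field $\chi$ by
$\pm\ka\sum_{i<j}l_i$. The $\psi$'s to its left act on a bra of momentum at most
$L/4\ka$, so only $\sum_{i<j}l_i\leq L/4\ka$ contributes. This puts the
$\chi_1$'s in $y\leq L/2$ and the $\chi_2$'s in $y\geq-L/2$, as required.

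All remaining contributions contain a near part or a high part. From
(\ref{split}), (\ref{sharp}) and (\ref{high}) we find
\begin{equation}\label{key}
\|\partial_L\varphi_L\|\leq
C_n\,e^{2cnL}\big(e^{-L^2/8}+e^{-\sigma L/8\ka}\big).
\end{equation}
This is integrable if $\sigma/8\ka>2cn$, that is, if
\begin{equation}\label{cond}
C_*N\ka<1,\qquad C_*=256\,c .
\end{equation}
In that case $\varphi_L$ converges in norm to a normal functional $\varphi$ on
$\hN_0$, whose values are given by (\ref{point}).

\subsection{Back to spacelike separation.}

In (\ref{point}) the wedges are separated in imaginary time. We rotate this
into a spacelike separation by a complex boost, a device familiar from the
study of nuclearity \cite{bdl}. For real $\zeta$ define
\begin{equation}
F(\zeta)=\br{\Omega|X\exp(-ie^{-\zeta}P+ie^{\zeta}Q)\,Y|\Omega}
=\br{\Omega|Y\exp(ie^{-\zeta}P-ie^{\zeta}Q)\,X|\Omega}.
\end{equation}
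The two expressions agree because the translation moves $Y$ further into the
left wedge. The first continues to a bounded analytic function for
$0\leq{\rm Im}\,\zeta\leq\pi/2$, and the second for
$-\pi/2\leq{\rm Im}\,\zeta\leq0$. So $F$ is bounded and analytic in the whole
strip, and Poisson's formula gives
\begin{equation}\label{poisson}
F(0)=\int\frac{dt}{2\pi\cosh t}\,\big(F(t+i\pi/2)+F(t-i\pi/2)\big).
\end{equation}

Now $F(t+i\pi/2)=\br{\Omega|X\exp(-e^{-t}P-e^tQ)Y|\Omega}$ is (\ref{point})
evaluated on boosted words. By section 3.2 boosts are implemented on $\cK$ by
unitaries that commute with $S_1$ and $S_2$ and are strongly continuous in $t$.
Hence $F(t+i\pi/2)=\varphi^t(\hX\hY)$, for a norm continuous family of normal
functionals with $\|\varphi^t\|=\|\varphi\|$. Similarly $F(t-i\pi/2)$ is the
value on $\hX\hY$ of the adjoint functional
$Z\mapsto\overline{\varphi^t(Z^*)}$. The integral (\ref{poisson}) therefore
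defines a normal functional on $\hN_0$.

The number $F(0)$ is the vacuum expectation value of a product of words in the
two wedges adjacent to the diamond $(-1,0)\times(0,1)$. On $\cK$ the unitary
$e^{-iP_2+iQ_2}$ moves $\hY$ to the same position and leaves $\hX$ fixed. Any
other diamond is brought to this one by translations and dilations of $x$ and
$y$. These are implemented on both Hilbert spaces, and replace $\ka$ by
$\ka/|O|$. Condition (\ref{cond}) then becomes (\ref{large}).

For every large diamond, then, the vacuum expectation values of the words in
the two adjacent wedges define a normal functional on the algebra of hatted
words. It is positive on a dense $*$-subalgebra, so it is a state. The GNS
representation of a normal state is normal, and here it is the representation
that removes the hats.

We can now return to the scalar fields. On a bounded interval $\theta$ agrees
with a Schwartz function. There the even fermion algebra of each line is thus
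in a multiple of its vacuum representation, and contains a copy of the
operators $e^{ij(f)}$. Let $\hN(O)$ be defined as in (\ref{wedge}) and
(\ref{local}), with the right wedge built from these copies on line 1 and the
left wedge on line 2. Restricting the above representation to $\hN(O)$ and to
the invariant subspace $\cH$, we arrive at the following result.

\medskip\noindent
{\it For every large diamond there is a normal $*$-homomorphism $\pi_O$ from
$\hN(O)$ onto $\cN(O)$ that sends each generator to the corresponding operator
on $\cH$.}

\medskip\noindent
If $O'\subset O$ are both large, then $\hN(O)\subset\hN(O')$ and $\pi_O$ is the
restriction of $\pi_{O'}$, since the two agree on generators.

\subsection{Completeness of the local observables.}

We first show that the center of $\hN(O)$ does not depend on $O$. Conjugation
by $e^{isP_1}$ moves the edge $x_2$ and nothing else, and for $s\geq0$ it maps
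$\hN(O)$ into itself. Any two translates of the center therefore commute.
Together they generate an abelian algebra that is invariant under $e^{isP_1}$.
By the Borchers--Arveson theorem the translations are inner on this algebra,
and so act trivially. The same holds for $P_2$, $Q_1$ and $Q_2$, which move the
other three edges. All the algebras $\hN(O)$ thus have the same center $\cZ$.

The kernel of $\pi_O$ is $(1-e)\hN(O)$ for a projection $e\in\cZ$, which is
determined by the restriction of $\pi_O$ to $\cZ$. Let $O_\tau=O+z(\tau)$ be as
in statement (1). For nearby values of $\tau$ the intersection of two of these
diamonds is still large, and both homomorphisms are restrictions of the one
belonging to the intersection. Hence $e$ does not depend on $\tau$.

Suppose now that $Z$ commutes with all $\cM(O_\tau)$, so that $Z\in\cN(O_\tau)$
for every $\tau$. For each $\tau$ it has a unique preimage in $e\hN(O_\tau)$.
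Preimages for nearby $\tau$ coincide, because the homomorphism of the
intersection is injective on the part cut out by $e$. So there is a single
operator $\widehat Z$ with
\begin{equation}
\widehat Z\in\bigcap_\tau\hN(O_\tau),\qquad \pi_{O_\tau}(\widehat Z)=Z .
\end{equation}

At this point the doubling pays off. The algebra $\hN(O_\tau)$ uses line 1 only
for a right wedge. It therefore commutes with the {\it left} words built on
line 1 with the same apex, by the argument given below (\ref{wedge}). Letting
$\tau\to+\infty$, we see that $\widehat Z$ commutes with all even polynomials in
$\chi_1$, and with all even polynomials in $S_1^*\psi_1S_1$. By section 3.2 it
then commutes with $Q_1$ and $P_1$, hence with $S_1$, and hence also with the
even polynomials in $\psi_1$. Letting $\tau\to-\infty$, and using right words on
line 2, gives the same for line 2. Thus $\widehat Z\in\cZ$.

It follows that $Z$ is central in every $\cN(O_\tau)$. In particular it
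commutes with all of $\cA$ and all of $\widetilde\cB$. Then it commutes with
$P$, $Q$ and $S$, and so with all of $\cB$. Hence $Z$ is a number. This proves
statement (1).

Statement (2) follows by the Reeh--Schlieder argument. Choose a large diamond
$O_0$ whose closure lies in $O$, and let $\Psi$ be orthogonal to
$\cM(O)\Omega$. For $Z_i\in\cM(O_0)$, the function
$\br{\Psi|Z_1(z_1)\cdots Z_m(z_m)|\Omega}$ vanishes for small translations
$z_i$. Since $P$ and $Q$ are positive it is the boundary value of an analytic
function, and so it vanishes identically. By (1) this implies $\Psi=0$.

\subsection{Some physical consequences.}

The fields of the exchange algebra are limits of local observables. Let
$Z\in\cM(O)$, and let $a$ be the operator on $\cH_{in}$ obtained by taking the
expectation value of $Z$ in the vacuum of $\cH_{out}$. Moving $Z$ along an
in-going ray, we have in the weak operator topology
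\begin{equation}\label{lsz}
\lim_{t\to-\infty}e^{itQ}Ze^{-itQ}=a,\qquad
\lim_{t\to+\infty}e^{itQ}Ze^{-itQ}=S^*aS .
\end{equation}
To check the first limit, act on a vector $b\xi$, where $Q\xi=0$ and
$b\in\cB(J)$ with $J$ bounded. Such vectors span a dense set. For very negative
$t$ the translated operator commutes with $b$ and gives $b\,e^{itQ}Z\xi$. This
tends weakly to $ba\xi$, because $e^{itQ}$ tends weakly to the projection on
$Q=0$. The second limit follows in the same way from $SZS^*$, which commutes
with $\cB(<y_1)$ and yields the same $a$. By (2), for large $O$ the vectors
$a\Omega$ are dense in $\cH_{in}$. The corresponding statements hold along
out-going rays.

Thus $S$ is the scattering matrix of a local theory. Its operators $\phi_{in}$
are reached in the far past and its operators $\phi_{out}$ in the far future,
and the exchange algebra (\ref{ex}) relates observables at {\it timelike}
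separation. On a Cauchy surface that enters the black hole, statement (1)
provides a complete set of observables that commute exactly whenever their
diamonds are spacelike separated. Those behind the horizon commute with all of
the Hawking radiation. The condition (\ref{large}) is boost invariant, so it is
not affected by the growing factor $e^{(v-u)/4M}$ in (\ref{ex}).

The sharp complementarity of statement (3) also fails for every finite $N$.
Given an interval $J$ that ends before the horizon, take a large exterior
diamond whose $y$-range lies to the future of $J$. Its algebra lies in
$\cR(0,0)$ and commutes with $\widetilde\cB(J)$. By (2) it creates a dense set
of states, whereas $\widetilde\cB(<0)$ creates only states with $P=0$.

\section{Concluding Remarks.}

We have shown that the exchange algebra of \cite{svv}, for finitely many matter
fields, belongs to a theory with a complete set of observables in bounded
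regions. This extends the wedge locality of \cite{dt,tanimoto,pt} to all
diamonds of area larger than $C_*N\ka$. For infinitely many fields no such
observables exist, and the complementarity proposed in \cite{svv} becomes a
theorem.

We have not decided what happens in smaller diamonds, nor tried to optimize
$C_*$. The area $C_*N\ka$ scales in the same way as the square $\pi N\ka/3$ of
the Hagedorn length found in \cite{dfg}. This suggests that a minimal size may
really be present, and our result is consistent with the arguments of
\cite{dfg,cardy} against point-like fields. Our proof gives the existence of
the local observables, but no formula for them. We have also not proved the
split property, by which separated regions would act on different tensor
factors of the Hilbert space.

Finally, the model contains only the shock wave interaction of the $s$-wave
sector. It omits the direct propagation through the collapsing star and the
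decrease of the mass, so it does not decide the fate of the information. In
four dimensions there are infinitely many partial waves, coupled with a
strength that depends on the angle. It would be interesting to know whether
they behave like the case of finite or of infinite $N$.

\end{document}
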